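\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}
\newenvironment{definition}[1][Definition]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newenvironment{remark}[1][Remark]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Constructing nearly bent functions in odd dimension with an almost exponentially small error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bent functions exist only in even dimension. How closely they can be imitated in odd dimension is the problem of the covering radius of the first-order Reed--Muller code. Patterson and Wiedemann conjectured, and Schmidt proved, that all Walsh coefficients of a Boolean function in $n$ variables can be made at most $(1+o(1))2^{n/2}$ in absolute value. The error term in that proof is at best of order $\sqrt{(\log n)/n}$. In this paper, we show that for every large odd $n$ there is a balanced Boolean function whose Walsh coefficients are at most $(1+2^{-cn/(\log n)^{12}})2^{n/2}$ in absolute value, where $c>0$ is an absolute constant. Hence the covering radius is $2^{n-1}-2^{n/2-1}(1+2^{-cn/(\log n)^{12}}\vartheta)$ with $0\leq\vartheta\leq1$. The functions are obtained by repeatedly modifying pieces of Maiorana--McFarland type with functions of linear forms, alternately on the side of the function and on the side of its Walsh transform.
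\end{abstract}

\section{Introduction}

The bent functions of Rothaus \cite{R1976} are the Boolean functions whose Walsh transform has constant absolute value. They are as far as possible from the affine functions, which explains their role in cryptography and coding theory \cite{C2010}. They exist only when the number $n$ of variables is even, and they are never balanced. Write the covering radius of the first-order Reed--Muller code of length $2^n$ as
$$
\rho_n=2^{n-1}-\mu_n2^{n/2-1}.
$$
Then $\mu_n$ is the minimum of $2^{-n/2}\max_u|\W_f(u)|$ over all Boolean functions $f$ in $n$ variables. Let $\mu_n'$ be the same minimum over balanced functions. Parseval's identity gives $1\leq\mu_n\leq\mu_n'$, and $\mu_n=1$ for even $n$.

For odd $n$, quadratic functions give $\mu_n\leq\sqrt2$, with equality for $n\leq7$ \cite{BW1972,M1980}. Patterson and Wiedemann \cite{PW1983} showed that $\mu_n\leq\sqrt{729/512}$ for $n\geq15$, and conjectured that $\mu_n\to1$. Dobbertin \cite{D1995} made the same conjecture for $\mu'_n$. Idempotents and rotation symmetric functions have been a main source of good examples \cite{FF1998,KMY2007}. Kavut and Y\"ucel \cite{KY2010} found $\rho_9\geq242$, and equality was recently established by Wang, Lou and Wang \cite{WLW2026}.

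Schmidt \cite{S2019} proved both conjectures, using Gauss sums and discrepancy theory. He obtained $\mu_n\leq1+12\sqrt{\log(2v)/v}$, where $v$ is a power of $7$ and $n$ is a suitable multiple of $3v/7$. This error term is at best of order $\sqrt{(\log n)/n}$, and we know of no better published estimate.

In this paper, we prove that
\begin{equation}\label{main}
1\leq\mu_n\leq\mu_n'\leq1+2^{-cn/(\log n)^{12}}
\end{equation}
for all large odd $n$. Walsh coefficients are integers, so $\mu_n-1$ is at least of order $2^{-n}$ for odd $n$. Thus (\ref{main}) determines $-\log(\mu_n-1)$ up to a power of $\log n$.

Our starting point is the construction of Tang, Qi, Zhou and Fan \cite{TQZF2015}, which extends one of Mesnager \cite{M2014}. They add a function $F$ of linear forms to a bent function and read off the new spectrum from the Fourier expansion of $(-1)^F$. We let the linear forms vary from one coset to another, as in the Maiorana--McFarland construction \cite{M1973}. We record the result in a matrix, as in Agievich's bent rectangles \cite{A2002}. Our matrices describe real-valued functions, which are rounded to Boolean functions only at the end.

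The construction has three parts. First, we raise a constant value almost to $\pm1$ by a stopped random walk whose steps create Walsh coefficients of exactly the permitted size. This is efficient only to a modest precision. Second, we reach high precision by a cruder correction. It creates Walsh coefficients that are too small, but only on a small set. We correct those in the same way from the other side, and continue alternately. Third, we pack copies of the resulting matrix so that almost no row or column stays empty.

The paper is organized as follows. Section II fixes notation and gives two basic lemmas. Section III contains the construction. Sections \ref{subA} and \ref{subB} provide the building blocks, Section \ref{subC} the high-precision correction, Section \ref{subD} the alternating recursion, and Section \ref{subE} the packing and the proof of (\ref{main}). Section IV concludes the paper.

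\section{Preliminaries}

Logarithms are to base $2$ from now on. For a real function $\varphi$ on $\F^n$, put
$$
\W_\varphi(u)=\sum_x\varphi(x)(-1)^{u\cdot x},\qquad \widehat\varphi(u)=2^{-n}\W_\varphi(u).
$$
For a Boolean function $f$, we write $\W_f$ for the Walsh transform of $(-1)^f$. The \emph{top} of a nonzero vector $s\in\F^T$ is the largest $j$ with $s_j=1$.

Let $M$ be a real matrix whose rows and columns are labelled by vector spaces over $\F$. A \emph{line} is a row or a column. The \emph{functions} of row $y$ and of column $u$ are
$$
M_y(x)=\sum_uM(y,u)(-1)^{u\cdot x},\qquad M^u(v)=\sum_yM(y,u)(-1)^{v\cdot y}.
$$
The mean square of the function of a line is the sum of the squares of its entries. A line has \emph{modulus} $\theta$ if its function has absolute value $\theta$ everywhere. Line functions multiply under tensor products. We write $e_{y,u}$ for the matrix whose only nonzero entry is a $1$ at $(y,u)$.

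\begin{definition}
A matrix is \emph{admissible} if it has twice as many rows as columns, its row functions are bounded in absolute value by $1$, and its column functions by $\sqrt2$. The \emph{deficit} of row $y$ is $1-\sum_uM(y,u)^2$. The deficit of column $u$ is $1-\frac12\sum_yM(y,u)^2$.
\end{definition}

Let $M$ have size $2^{m+1}\times2^m$, and put $n=2m+1$ and $\varphi(x,y)=M_y(x)$. Every real function on $\F^m\times\F^{m+1}$ arises in this way, and $\W_\varphi(u,v)=2^mM^u(v)$. So $M$ is admissible exactly when $|\varphi|\leq1$ and $|\W_\varphi|\leq2^{n/2}$. The average row deficit and the average column deficit both equal the mean of $1-\varphi^2$.

We often copy a matrix with row labels $\F\times Y$ and column labels $U$ into the rows $\{y_0,y_1\}\times Y$ and the columns $\{u_0\}\times U$ of a larger matrix, where $y_0\neq y_1$. Any two points form an affine line. Hence this preserves the maximum absolute value and the mean square of each line function.

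We use Bernstein's inequality in the following form. If independent random variables $X_i$ have mean $0$, satisfy $|X_i|\leq2$, and have total variance at most $V$, then
\begin{equation}\label{bern}
\Pr\Big(\Big|\sum_iX_i\Big|>\sqrt{2Vt}+\tfrac43t\Big)\leq2e^{-t}.
\end{equation}
By a theorem of Hoeffding \cite[Theorem 4]{H1963}, the expectation of a continuous convex function of a sample sum is no larger without replacement than with replacement. The proof of (\ref{bern}) uses only exponential moments. So (\ref{bern}) also holds when the $X_i$ come in independent groups, each sampled without replacement from a population of mean $0$.

\begin{lemma}\label{round}
Let $n=2m+1\geq3$. Suppose that an admissible $2^{m+1}\times2^m$ matrix has a zero column and has average row deficit at most $\delta$. Then some balanced Boolean function $f$ in $n$ variables satisfies
$$
\max|\W_f|\leq2^{n/2}\big(1+2\sqrt{2n\delta}\big)+\tfrac83n .
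$$
\end{lemma}
\begin{proof}
Round the values of $\varphi$ independently to $\pm1$, preserving their expectations. Apply (\ref{bern}) with $t=n$ and $V=\delta2^n$. For some outcome, every Walsh coefficient changes by at most $\Delta=\sqrt{2n\delta}\,2^{n/2}+\frac43n$. The zero column gives a coefficient of absolute value at most $\Delta$. Move it to the origin by adding a linear function. Changing at most $\Delta/2$ values then balances the function, and this changes each coefficient by at most $\Delta$.
\end{proof}

Let $G$ be a vector space over $\F$. For $s\in\F^T$ and $\tau\in G^T$, define an affine map $\Gamma_{s,\tau}:G^T\to G^T$ by
$$
\Gamma_{s,\tau}(t)_j=t_j+\sum_{i\geq j}s_i(t_i+\tau_i).
$$
It is the identity when $s=0$, and $\Gamma_{s,\tau}(t)+t$ is linear in $s$.

\begin{lemma}\label{chain}
Let $s\neq0$ have top $j$. Then $\Gamma_{s,\tau}(t)_i=t_i$ for $i>j$, and the image of $\Gamma_{s,\tau}$ is $\{u:u_j=\tau_j\}$. Each fibre is an affine subspace that $t\mapsto t_1$ maps bijectively onto $G$.
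\end{lemma}
\begin{proof}
Put $u=\Gamma_{s,\tau}(t)$. The definition gives $u_i=t_i$ for $i>j$ and $u_j=\tau_j$. For $i<T$ we have $u_i+u_{i+1}=t_i+t_{i+1}+s_i(t_i+\tau_i)$. So $u$ and $t_1$ determine $t$, and each fibre has at most $|G|$ points. The image has at most $|G|^{T-1}$ points, so both bounds are equalities.
\end{proof}

\section{Nearly bent functions in odd dimension}

\subsection{Marking the columns of a diagonal matrix}\label{subA}

Let $T\geq1$ and $1\leq h\leq\kappa$ with $\kappa$ even. Fix a bent function $B$ on $\F^\kappa$, and put
$$
\Omega=(\F^h)^T\times(\F^\kappa)^T .
$$
A label $(\xi,t)\in\Omega$ is \emph{normal} if all $\xi_i$ are nonzero, and \emph{special} otherwise. At most a fraction $T2^{-h}$ of the labels are special. The \emph{index} of a special label is the largest $j$ with $\xi_j=0$. Its \emph{record} consists of the last $\kappa-h$ coordinates of $t_j$.

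Choose $R_1,\dots,R_T\in\F^{\kappa-h}$ and a linear map $A:\F^T\to\F^{\kappa-h}$. For $s\in\F^T$, define an $\Omega\times\Omega$ matrix $N_s$ as follows. Its special rows are zero. A normal row $(\xi,t)$ has the single nonzero entry $(-1)^{B(t_1)}$, in the column
$$
\Big(\Gamma_{s,0}(\xi),\ \Gamma_{s,\tau}(t)+\big((0,As),\dots,(0,As)\big)\Big),\qquad\text{where }\tau_i=(\xi_1,R_i).
$$
The matrix $N=N_0$ is diagonal and does not depend on the choices.

\begin{lemma}\label{mark}
(a) Fix a normal row and an argument of its function. There is $z\in\F^T$ such that, for all $s$, the value of this row function for $N_s$ is $(-1)^{s\cdot z}$ times its value for $N$.

(b) Let $s\neq0$ have top $j$. Every nonzero column of $N_s$ is special, has index $j$ and record $R_j+As$, and has modulus $2^{\kappa/2}$.
\end{lemma}
\begin{proof}
Part (a) holds because the column of the nonzero entry is an affine function of $s$. In (b), the index and the record are given by Lemma \ref{chain}. Block $j$ of the second part of the column label also contains $\xi_1$. Hence the column determines $\xi$, again by Lemma \ref{chain}. The rows that meet the column therefore form an affine subspace parametrized by $t_1$. So each value of the column function is, up to sign, a Walsh coefficient of $B$.
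\end{proof}

\subsection{Completing a constant to modest precision}\label{subB}

Let $w\geq1$, $m\geq4w^2+w$ and $G=\F^2$. Write a vector of $\F^m$ as
$$
t=(t^1,\dots,t^{2w},t'',t'),\qquad t^i\in G^w,\quad t'\in\F^w,
$$
where $t''$ holds the remaining coordinates. Let $S$ be the diagonal $2^m\times2^m$ matrix with entries $\prod_i(-1)^{B_0(t^i_1)}$, where $B_0(g_1,g_2)=g_1g_2$.

The \emph{flag} of a pair $(y,u)\in\F^m\times\F^m$ is $\mathrm{fl}(y,u)=y'+u'\in\F^w$. For a matrix $Q$, let $Q^{(\gamma)}$ consist of the entries with flag $\gamma$. For $z\in\F^w$ we have
\begin{equation}\label{shift}
\sum_uQ(y,u)(-1)^{u\cdot x+\mathrm{fl}(y,u)\cdot z}=(-1)^{y'\cdot z}\,Q_y\big(x+(0,\dots,0,z)\big).
\end{equation}

\begin{lemma}\label{walk}
Let $v\in[-1,1]$ and $\theta\in\{\sqrt2,1/\sqrt2\}$. There is a $2^m\times2^m$ matrix $Q$ with $Q^{(0)}=vS$ and the following properties.

(a) Every row function is bounded by $1$ and has mean square at least $1-4\cdot0.97^w$.

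(b) For $\gamma\neq0$, every nonzero column of $Q^{(\gamma)}$ has modulus $\theta$. If two distinct nonzero flags have the same top, their matrices have no nonzero column in common.
\end{lemma}
\begin{proof}
We build a binary tree. A node of depth $d$ is a word $\nu\in\F^{d-1}$. It carries a value $v_\nu$, and the root carries $v$. Put $\delta_\nu=1-|v_\nu|$. The node is a leaf if $d=w+1$ or $\delta_\nu<2^{-w}$. Otherwise let $j_\nu\geq0$ be the least integer with $\sigma_\nu=\theta2^{-j_\nu}\leq\delta_\nu$. Give the children $\nu0$ and $\nu1$ the values $v_\nu+\sigma_\nu$ and $v_\nu-\sigma_\nu$.

All values lie in $[-1,1]$, and $\sigma_\nu>\delta_\nu/2$. Hence $j_\nu\leq w+1$. A child has $\delta<3\sigma_\nu$, so its step is at most $2\sigma_\nu$. Thus the integers
$$
r_\nu=j_\nu+d-1
$$
satisfy $d-1\leq r_\nu\leq2w$ and do not decrease along a branch.

For a non-leaf $\nu$ of depth $d$, define $\Delta_\nu(t)\in\F^m$ as the sum of three vectors.
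\begin{itemize}
\item In each component $i\leq r_\nu$, the first vector has $t^i_d+\tau^i_\nu$ in blocks $1,\dots,d$. Here $\tau_\nu^i=(0,\nu_i)$ for $i<d$, and $\tau_\nu^i=0$ for $i\geq d$.
\item The second vector has $(1,0)$ in every block of component $d$.
\item The third vector is the $d$-th unit vector in the last part $\F^w$.
\end{itemize}
Given $t$ and $x$, walk down from the root, moving from $\nu$ to the child with last letter $x\cdot\Delta_\nu(t)$. Let $\Phi_t(x)$ be the value of the leaf reached. Define $Q$ by $Q_t(x)=S_t(x)\Phi_t(x)$.

For uniform $x$, the third vectors make the successive moves independent and fair. At each move, the conditional expectation of $\sqrt\delta$ is multiplied by at most $\frac12(\sqrt{1/2}+\sqrt{3/2})<0.97$. The walk either makes $w$ moves or ends with $\delta<2^{-w}$. So the mean of $1-\Phi_t^2$ is at most $2(0.97^w+2^{-w})$. This proves (a).

Write $\nu|i$ for the ancestor of $\nu$ of depth $i$. Then
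$$
\Phi_t(x)=v+\sum_\nu\sigma_\nu(-1)^{x\cdot\Delta_\nu(t)}\prod_{i<d}\frac{1+(-1)^{\nu_i+x\cdot\Delta_{\nu|i}(t)}}2 ,
$$
where $\nu$ runs over the non-leaves and $d$ is its depth. Expanding the product gives
$$
Q=vS+\sum_\nu\ \sum_{I\subseteq\{1,\dots,d-1\}}\pm\,\sigma_\nu2^{1-d}M_{\nu,I}.
$$
Here row $t$ of $M_{\nu,I}$ has the single nonzero entry $S(t,t)$, in column $t+\Delta_\nu(t)+\sum_{i\in I}\Delta_{\nu|i}(t)$. Its flag is the indicator vector of $I\cup\{d\}$.

On each component $i\leq r_\nu$, the map from rows to columns is a translate of a map $\Gamma_{s,\tau}$ in which $s$ has top $d$. On every other part it is a translation, because $r$ does not decrease along the branch. By Lemma \ref{chain} and the bentness of $B_0$, the nonzero columns of $M_{\nu,I}$ have modulus $2^{r_\nu}$. Also $\sigma_\nu2^{1-d}2^{r_\nu}=\theta$.

Finally, let $i<d$. In a nonzero column of $M_{\nu,I}$, block $d$ of component $i$ equals $(1,\nu_i)$ if $i\in I$, and $(0,\nu_i)$ otherwise. So for fixed $d$ the column determines $(\nu,I)$. This proves (b).
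\end{proof}

The next lemma provides the matrix from which the recursion starts.

\begin{lemma}\label{start}
Let $a\geq3$ and $w=300a$. For some $m=O(a^4)$ with $m\geq4w^2+w$, there is an admissible $2^{m+1}\times2^m$ matrix $E$ in which every line has deficit at most $2^{-12a}$.
\end{lemma}
\begin{proof}
Put $\varepsilon=2^{-12a-1}$, so that $4\cdot0.97^w\leq\varepsilon$. Call an admissible matrix \emph{good} if its nonzero rows have deficit at most $\varepsilon$ and its nonzero columns have modulus $\sqrt2$.

Take $Q$ from Lemma \ref{walk}, of order $2^{4w^2+w}$, with $v=0$ and $\theta=\sqrt2$. Take the matrices $N_\gamma$ with $T=w$ and with $h=\kappa$ even and $2w\leq2^h\leq8w$. Consider $\sum_\gamma Q^{(\gamma)}\otimes N_\gamma$. At least half of its rows are nonzero. By Lemma \ref{mark}(a) and (\ref{shift}), these have functions bounded by $1$, of mean square at least $1-\varepsilon$. Flags with different tops give columns with different indices. So every nonzero column has modulus $\sqrt2\cdot2^{h/2}$.

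Tensor this matrix with the single row $2^{-h/2}((-1)^{B(u)})_{u\in\F^h}$. Then add zero rows until there are twice as many rows as columns. The result is a good matrix $\Pi$ with labels of length $O(w^2)$, in which at least a fraction $1/(32w)$ of the rows are nonzero.

Now let $M$ be any good matrix. Summing the squares of its entries shows that it has at least twice as many nonzero rows as nonzero columns. So it has at most twice as many zero rows as zero columns. After tensoring with the identity of order $2$, group the zero rows in pairs $\{y_0,y_1\}$, and give each pair its own zero column $u_0$. Tensor with the identity whose order is the number of columns of $\Pi$, and copy $\Pi$ into the block of each triple $(y_0,y_1,u_0)$. The new matrix is good, and the fraction of zero rows has been multiplied by at most $1-1/(32w)$.

Start from the $2\times1$ zero matrix and repeat this $O(wa)$ times. We obtain a function $\varphi$ on $\F^d$, with $d=O(a^4)$ odd, such that $|\varphi|\leq1$, $|\W_\varphi|\leq2^{d/2}$, and $1-\varphi^2$ has mean at most $2\varepsilon$.

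Let $m=\max(d,4w^2+w)$. Multiply $\varphi$ by the sign function of a bent function in $2m+1-d$ further variables. In $\F^{2m+1}$ take the $m$-dimensional subspace
$$
X=\{(x,x,x',0):x\in\F^d,\ x'\in\F^{m-d}\}.
$$
Both $X$ and $X^\perp$ project onto the first $d$ coordinates. Choose linear coordinates in which $X$ is the space of arguments of the row functions, and let $E$ be the resulting matrix. Its rows correspond to cosets of $X$, and its columns to cosets of $X^\perp$ in the Walsh domain. So each line sees all values of $\varphi^2$, or of $\W_\varphi^2$, equally often. Every deficit is therefore at most $2\varepsilon$.
\end{proof}

\subsection{Corrections of high precision}\label{subC}

From now on $L$ is a sufficiently large integer. Put $a=\lceil\log 8L\rceil$ and $w=300a$, and take $m$ and $E$ from Lemma \ref{start}. Set
$$
\kappa=2m+40a,\qquad b=m+30a,\qquad q=\kappa-5a,\qquad\eta=a/\kappa .
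$$
Note that $m+b=\kappa-10a$ and $(1-\eta)q\geq\kappa-6a$. The \emph{level} of $\beta=(\beta_1,\dots,\beta_L)\in(\F^b)^L$ is the largest $\ell$ with $\beta_\ell\neq0$, and is $0$ if $\beta=0$.

\begin{lemma}\label{close}
Let $m'\in\{m,m+1\}$. Let $\Phi:\F^{m'}\to[-1,1]$ be such that $1-\Phi^2$ has mean at most $2^{-12a}$. Then there is $\Psi:\F^{m'}\times(\F^b)^L\to[-1,1]$ such that $1-\Psi^2$ has mean at most $2^{-bL}$, $\widehat\Psi(u,0)=\widehat\Phi(u)$, and
$$
|\widehat\Psi(u,\beta)|\leq2^{-\kappa\ell/2-1}\qquad\text{whenever $\beta$ has level }\ell\geq1 .
$$
\end{lemma}
\begin{proof}
Put $\Psi_0=\Phi$. We construct $\Psi_\ell$ on $\F^D$, where $D=m'+b\ell$. For each point $x$ in the domain of $\Psi_{\ell-1}$, choose $2^b$ numbers in $[-1,1]$ with mean $\Psi_{\ell-1}(x)$, all but at most one of which are $\pm1$. Assign them to the points $(x,z)$, $z\in\F^b$, in uniformly random order, independently for different $x$. Then $1-\Psi_\ell^2$ has mean at most $2^{-b\ell}$, and the Fourier coefficients of lower level are unchanged.

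Let $\varepsilon$ be the mean of $1-\Psi_{\ell-1}^2$. A coefficient of level $\ell$ equals
$$
2^{1-D}\sum_x\pm\sum_{z\cdot\beta_\ell=0}\big(\Psi_\ell(x,z)-\Psi_{\ell-1}(x)\big).
$$
Apply (\ref{bern}) with $V=2^{D-1}\varepsilon$ and $t=D$. For some outcome, all these coefficients are at most $2\sqrt{\varepsilon D2^{-D}}+3D2^{-D}$ in absolute value.

We have $D\leq\kappa\ell\leq2^{a\ell}$ and $\kappa\ell-D\leq(\ell-1)m+10a\ell$. Moreover $\varepsilon\leq2^{-12a}$ if $\ell=1$, and $\varepsilon\leq2^{-b(\ell-1)}$ if $\ell\geq2$. In both cases $\varepsilon2^{\kappa\ell-D}\leq2^{-2a\ell}$. Also $D-\kappa\ell/2\geq10a\ell$. So the bound is at most $2^{-\kappa\ell/2}(2\cdot2^{-a\ell/2}+3\cdot2^{-9a\ell})$, which suffices. Take $\Psi=\Psi_L$.
\end{proof}

Let $\pi:\F^{\kappa^2}\to\F^q$ be the projection onto the first $q$ coordinates.

\begin{lemma}\label{code}
Let $k$ and $\ell_0$ be integers with $0\leq(1-\eta)\ell_0\leq k\leq\ell_0\leq L$. Put $Z=\F^{(m+b)\ell_0+1}\times\F^{m+1}$. There are linear maps
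$$
c_i:(\F^b)^L\to\F^{\kappa^2},\qquad\chi_i:Z\to\F^q\qquad(1\leq i\leq k+L)
$$
with the following properties for every $1\leq\ell\leq L$.

(a) If $\beta$ has level $\ell$, then $c_i(\beta)=0$ for all $i>k+\ell$, and for at most $\eta\ell$ of the indices $i\leq k+\ell$.

(b) If $\beta$ has level $\ell$, then $\pi c_i(\beta)\neq0$ for some $i$.

(c) If $\beta$ has level at most $\ell$ and $\zeta\in Z$ is nonzero, then $\chi_i(\zeta)\neq\pi c_i(\beta)$ for more than $\eta\ell$ of the indices $i\leq k+\ell$.
\end{lemma}
\begin{proof}
Choose all maps independently and uniformly, subject to $c_i$ depending only on the $\beta_j$ with $j\geq i-k$. If $\beta$ has level $\ell$, the values $c_i(\beta)$ with $i\leq k+\ell$ are independent and uniform. For a given $\ell$, the probabilities that (a), (b) and (c) fail are at most
$$
2^{b\ell}\big(2L\,2^{-\kappa^2}\big)^{\eta\ell},\qquad2^{(b-q)\ell},\qquad2^{(m+b)(\ell_0+\ell)+2}\,(2L+1)^{\eta\ell}\,2^{-q(1-\eta)(\ell_0+\ell)},
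$$
respectively. Each of these is at most $2^{2-3a\ell}$. Their sum over all $\ell$ is less than $1$.
\end{proof}

We fix such maps for each pair $(k,\ell_0)$.

\subsection{The alternating recursion}\label{subD}

Use the set $\Omega$ of Section \ref{subA} with $T=w+\kappa^2$, $h=a$, and $\kappa$ as above. At most $1/100$ of its labels are special. A record has $4a+q$ coordinates, and its first $a$ coordinates are called the \emph{age} of the label.

Lines will be labelled by several binary vectors, called \emph{registers}, followed by several elements of $\Omega$, whose places are called \emph{positions}. Row labels have one additional leading bit. The \emph{pattern} of a line is its sequence of labels at the positions, with every normal label replaced by $*$. A line is \emph{plain} if its pattern consists only of $*$'s.

\begin{theorem}\label{tile}
For each $\alpha\in\F^a$ there is an admissible matrix $P$ with $L+1$ registers $\F^{m+2}$ and $3L$ positions, together with a set of \emph{used} lines containing all nonzero lines, such that the following hold.

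(a) All plain lines are used, and every special label of a used line has age $\alpha$.

(b) Whether a line with $s\geq1$ special labels is used depends only on its pattern, its first $2s$ registers and, for a row, its leading bit.

(c) The deficits of the used rows sum to at most $2^{-L}$ times the number of plain rows.

(d) For each pattern, the fraction of its rows that are used equals the fraction of its columns that are used.
\end{theorem}

\begin{proof}
We first work with registers $\F^m$, counting the leading bit as part of the first register. We obtain (a), (b), (c) and the analogue of (c) for columns. Property (d) is arranged in Step 6.

\medskip
\emph{Step 1: jobs.} The construction is indexed by a forest of jobs. A \emph{row job} of generation $g$ has the following data:
\begin{itemize}
\item nonnegative integers $p$, $k$, $\ell_0$ and a \emph{weight} $\omega\leq L$, with $(1-\eta)\ell_0\leq k\leq\ell_0\leq\omega$, $p+k\leq2\omega$ and $g\leq\omega+1$;
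\item an identifier $\iota\in\F^{(m+b)\ell_0+1}$;
\item a matrix $C$ on the $g$-th register;
\item a tensor product $K$ with one factor for each other register and each position.
\end{itemize}
The factors of $K$ are $S$ at the registers after the $g$-th, and $N$ at the positions after the $p$-th. The nonzero rows of $K$ have modulus $1$, and its nonzero columns have modulus $2^{-\kappa k/2}$. The \emph{lines of the job} are the rows whose label outside register $g$ is a nonzero row of $K$. We put $\lambda=1$ and $\lambda'=\sqrt2$.

A \emph{column job} is defined in the same way with rows and columns exchanged, and with $\lambda=\sqrt2$ and $\lambda'=1$. The \emph{content} of a job is $\lambda C\otimes K$.

Put $K_0=S^{\otimes L}\otimes N^{\otimes3L}$. There are two jobs of generation $1$: a row job with $C=E$ and a column job with $C=E/\sqrt2$. Both have $K=K_0$ and content $E\otimes K_0$, and all their integers and identifiers are zero. Every later job has $k\geq1$ and $C=vS$ for some $v\in[-1,1]$.

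\medskip
\emph{Step 2: the terms of a job.} We describe a row job. A column job is treated by transposition.

If $g=1$, let $Q=C$ and regard all flags as zero. If $g\geq2$, take $Q$ from Lemma \ref{walk} with $\theta=\lambda'/\lambda$. For each row $y$ of $Q$, apply Lemma \ref{close} to $Q_y$ to obtain $\Psi_y$.

For $\gamma\in\F^w$ and $\beta\in(\F^b)^L$, form $K(y,\gamma,\beta)$ from $K$ as follows. For $1\leq i\leq k+L$, replace the factor $N$ at position $p+i$ by $N_s$, where
$$
s=(\gamma,c_i(\beta))\ \text{ if }i\leq k,\qquad s=(0,c_i(\beta))\ \text{ if }i>k.
$$
These positions exist because $p+k+L\leq3L$. The data defining $N_s$ at position $p+i$ are
$$
R_j=\begin{cases}(\alpha,g,k,\ell_0,\iota_i),&j\leq w,\\(\alpha,g,k,\ell_0,\chi_i(\iota,y)),&j>w,\end{cases}
\qquad A(s',s'')=(0,\pi s''),
$$
where $s'\in\F^w$ and $s''\in\F^{\kappa^2}$. Each of the integers $g,k,\ell_0$ is written in $a$ bits, and short vectors are padded with zeros. The vectors $\iota_1,\dots,\iota_k\in\F^q$ are consecutive pieces of $\iota$, and $\iota_i=0$ for $i>k$. For $g\geq2$ they hold all of $\iota$, because $qk\geq(\kappa-6a)\ell_0>(m+b)\ell_0$. The matrix $K(y,\gamma,0)$ does not depend on $y$, and we call it $K(\gamma)$.

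Consider
\begin{equation}\label{job}
\lambda\sum_{y,u,\beta}\widehat\Psi_y(u,\beta)\ e_{y,u}\otimes K\big(y,\mathrm{fl}(y,u),\beta\big).
\end{equation}
This is the content of the job plus \emph{terms} of two kinds.
\begin{itemize}
\item There is an \emph{exact term} $\lambda Q^{(\gamma)}\otimes K(\gamma)$ for each $\gamma\neq0$, if $g\geq2$. Its \emph{new lines} are its nonzero columns. Exactly $k$ factors $N$ have been replaced by some $N_s$ with $s\neq0$. So the new lines have modulus $\lambda\theta=\lambda'$.
\item There is a \emph{correcting term} for each $(y,u,\beta)$ with $\beta$ of level $\ell\geq1$, namely the corresponding summand of (\ref{job}). Its new lines are the nonzero columns of $e_{y,u}\otimes K(y,\mathrm{fl}(y,u),\beta)$, even when the coefficient vanishes.
\end{itemize}

In a correcting term, let $k+k'$ be the number of positions with $s\neq0$. Lemma \ref{code}(a) gives $(1-\eta)\ell\leq k'\leq\ell$, and all these positions are at most $p+k+\ell$. By Lemma \ref{close}, the new lines have modulus
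$$
\lambda|\widehat\Psi_y(u,\beta)|\,2^{\kappa k'/2}\leq\lambda/2\leq\lambda' .
$$
The matrix $2^{-\kappa k'/2}e_{y,u}\otimes K(y,\mathrm{fl}(y,u),\beta)$ has nonzero columns of modulus $1$ and nonzero rows of modulus $2^{-\kappa k'/2}$.

If $\omega+\ell\leq L$, the correcting term is therefore the content of a column job of generation $g+1$, whose lines are the new lines of the term. We give this \emph{child} the integers $p+k+\ell$, $k'$, $\ell$, the weight $\omega+\ell$, and the identifier $(u,\beta_1,\dots,\beta_\ell)$. It satisfies all the requirements of Step 1. If $\omega+\ell>L$, the term has no child.

Let $P$ be $E\otimes K_0$ plus all terms of all jobs. The used lines are the plain lines and the new lines of all terms.

\medskip
\emph{Step 3: different terms have no new line in common.} We argue by induction on the generation, and treat columns. A new column of a term of generation $g$ has at least one special label whose record shows generation $g$. All its other special labels show the same or a smaller generation. So the column is not plain, and it determines $g$.

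Suppose $g\geq2$. Replace the special labels of generation $g$ by normal labels. This gives a line of the parent job. By induction, different column jobs of generation $g-1$ have no line in common, so the parent is determined. Register $g-1$ of the column shows which label $y$ of the parent was used in creating the job. The records show $k$ and $\ell_0$, and these together with the parent determine $p$.

Thus two terms that share a column come from jobs that can differ only in their identifiers $\iota$ and $\tilde\iota$. For $g=1$ they come from the same job. Let $H$ be the set of $i$ such that the column has a special label of index greater than $w$ at position $p+i$. It is empty for an exact term, and equals $\{i:c_i(\beta)\neq0\}\neq\emptyset$ for a correcting term. So the two terms are of the same kind.

If both terms are exact, the records give $\iota=\tilde\iota$. The index at position $p+1$ gives the top of $\gamma$. Lemma \ref{walk}(b) then shows that the terms are equal.

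Now let both be correcting terms, given by $(y,u,\beta)$ and $(\tilde y,\tilde u,\tilde\beta)$. Let $\ell$ be the larger of their levels. Register $g$ gives $u=\tilde u$, and the records give
$$
\chi_i(\iota+\tilde\iota,y+\tilde y)=\pi c_i(\beta+\tilde\beta)\qquad(i\in H).
$$
By Lemma \ref{code}(a), $H$ omits at most $\eta\ell$ of the indices $i\leq k+\ell$. So Lemma \ref{code}(c) gives $\iota=\tilde\iota$ and $y=\tilde y$. Then $\pi c_i(\beta+\tilde\beta)=0$ for $i\in H$. The same holds for $i\notin H$, where both $c_i(\beta)$ and $c_i(\tilde\beta)$ vanish. Lemma \ref{code}(b) gives $\beta=\tilde\beta$.

\medskip
\emph{Step 4: admissibility, (a) and (b).} Every term is supported in the lines of its job and in its own new lines. By Step 3, $P$ therefore agrees with (\ref{job}) on the lines of a job. On the new lines of a term without a child, it agrees with that term, and these lines satisfy the required bound by Step 2.

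Fix a line of a row job, with label $y$ in register $g$. Fix an argument of its function, with component $x$ in register $g$. Each $s$ in Step 2 is linear in $(\gamma,\beta)$. By Lemma \ref{mark}(a), there are $z_0$ and $z$ such that the value of the row function is
$$
\pm\lambda\sum_{u,\beta}\widehat\Psi_y(u,\beta)(-1)^{u\cdot x+\mathrm{fl}(y,u)\cdot z_0+\beta\cdot z}.
$$
As in (\ref{shift}), this is $\pm\lambda$ times a value of $\Psi_y$. So $P$ is admissible. By Step 3, the summands of (\ref{job}) occupy different entries of the line. The sum of the squares of these entries is $\lambda^2\sum_{u,\beta}\widehat\Psi_y(u,\beta)^2$. Hence every line of a job has deficit at most $2^{-bL}$.

Property (a) holds by construction. The set of new lines of a term of generation $g$ is a product set. It is unrestricted at the registers after the $g$-th. At each position it is either the set of all normal labels or a set of special labels. Each of its lines has special labels from the generations $g,g-2,\dots$, and so has at least $g/2$ of them. This proves (b).

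\medskip
\emph{Step 5: the deficits.} Let a job have $M$ lines. Summing squares of entries in $K(y,\gamma,\beta)$ shows that the number of its nonzero columns is $2^{-\kappa k'}$ times the number of its nonzero rows. So the correcting terms of level $\ell$ have altogether at most
$$
M\,2^{m+1+b\ell-\kappa(1-\eta)\ell}\leq M\,2^{-8a\ell}
$$
new lines.

Let $M_0$ be the number of plain lines. Call the sum of the levels along the ancestry of a correcting term, including its own level, the total level of the term. There are $2^{j-1}$ compositions of $j$. So the correcting terms of total level $j$ have at most $M_02^{-7aj}$ new lines.

It follows that all jobs together have at most $2M_0$ lines. The correcting terms without a child have at most $M_02^{-7aL}$ new lines. New lines of exact terms have deficit $0$. So all deficits of used lines sum to at most $M_0(2^{1-bL}+2^{-7aL})\leq2^{-L}M_0/3$. This gives (c) for both rows and columns.

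\medskip
\emph{Step 6: symmetrization.} Let $U$ be the $4\times1$ matrix with entries $1,1,1,-1$. Its rows have modulus $1$ and its column has modulus $2$. So $P'=2^{-1/2}\,U\otimes P^{\mathsf T}$ is admissible, and it has the same size as $I_2\otimes P$. Its rows inherit their deficits and their used status from the columns of $P$, and its columns inherit them from the rows of $P$.

Replace $P$ by the block diagonal matrix with blocks $I_2\otimes P$ and $P'$. Put the two additional label bits into the first register, and enlarge each other register by tensoring with $I_4$. Properties (a), (b) and (c) are preserved. For each pattern, both fractions in (d) now equal the average of the two original fractions.
\end{proof}

\subsection{Packing and the covering radius}\label{subE}

\begin{theorem}\label{pack}
For every sufficiently large $L$ there is an admissible matrix that has a zero column, has average row deficit at most $2^{1-L}$, and has labels of length $O(L(\log L)^{12})$.
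\end{theorem}
\begin{proof}
Use $7L+1$ registers $\F^{m+2}$ and $6L$ positions. An element of $\Omega$ has $(w+\kappa^2)(a+\kappa)=O(a^{12})$ coordinates, which gives the stated length.

There are $2^a\geq8L$ ages. For every set $\mathcal A$ of at most $3L$ ages, choose an age $\alpha(\mathcal A)\notin\mathcal A$ so that the map $\mathcal A\mapsto\mathcal A\cup\{\alpha(\mathcal A)\}$ is injective. This is possible by Hall's theorem, applied to the biregular inclusion graph between the $i$-subsets and the $(i+1)$-subsets for each $i\leq3L$.

We treat the patterns $X$ with $s\leq3L$ special labels in order of increasing $s$, and place copies of the matrices of Theorem \ref{tile}. For a line of pattern $X$, its \emph{prefix} consists of its first $2s$ registers, together with the leading bit if it is a row. A line is \emph{free} if no earlier copy uses it. We maintain the following invariant: when $X$ is reached, whether a line of pattern $X$ is free depends only on its prefix, and there are twice as many free row prefixes as free column prefixes.

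Group the free prefixes of $X$ into triples of two row prefixes and one column prefix. Let $\mathcal A$ be the set of ages occurring in $X$. Into the block of each triple, copy the matrix of Theorem \ref{tile} with age $\alpha(\mathcal A)$. It occupies the registers $2s+1,\dots,2s+L+1$ and the first $3L$ positions at which $X$ has a $*$. Tensor it with $N$ at the other $*$ positions, with $e_{o,o}$ at each position where $X$ has a special label $o$, and with the identity on the remaining registers.

The plain lines of these copies are exactly the free lines of pattern $X$. Their other used lines have patterns with more special labels and with age set $\mathcal A\cup\{\alpha(\mathcal A)\}$. Such a pattern $Y$ determines $\mathcal A$, by injectivity. It then determines $X$, which is obtained by replacing the labels of age $\alpha(\mathcal A)$ by $*$. Different copies placed at $X$ have different prefixes. Hence no line is used twice.

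If $Y$ has $s+s'$ special labels, Theorem \ref{tile}(b) shows that the use of its lines depends only on the first $2s+2s'$ registers and the leading bit. By Theorem \ref{tile}(d), each copy uses twice as many row prefixes as column prefixes of $Y$. So the invariant holds for $Y$.

The sum of all copies is therefore admissible. By Theorem \ref{tile}(c), the deficits of the used rows sum to at most $2^{-L}$ times the number of all rows. Every unused row has more than $3L$ special labels. The fraction of such rows is at most $2^{6L}100^{-3L}\leq2^{-L}$.

Finally, a used line shows at most $3L+1$ different ages. So a column with $6L$ special labels of distinct ages is zero.
\end{proof}

\begin{theorem}\label{final}
There is an absolute constant $c>0$ such that, for every sufficiently large odd $n$, some balanced Boolean function $f$ in $n$ variables satisfies
$$
\max_u|\W_f(u)|\leq2^{n/2}\Big(1+2^{-cn/(\log n)^{12}}\Big).
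$$
\end{theorem}
\begin{proof}
Apply Lemma \ref{round} to the matrix of Theorem \ref{pack}. For large $L$, this gives a balanced function in an odd number $n_L$ of variables, with $L\leq n_L=O(L(\log L)^{12})$, whose Walsh coefficients are at most $2^{n_L/2}(1+2^{-L/3})$ in absolute value.

Given $n$, take the largest $L$ with $n_L\leq n$. Then $L\geq c'n/(\log n)^{12}$ for an absolute constant $c'>0$. Add a bent function in $n-n_L$ new variables. This preserves balancedness and multiplies the largest absolute Walsh coefficient by $2^{(n-n_L)/2}$.
\end{proof}

\begin{corollary}\label{radius}
For every sufficiently large odd $n$,
$$
2^{n-1}-2^{n/2-1}\Big(1+2^{-cn/(\log n)^{12}}\Big)\leq\rho_n<2^{n-1}-2^{n/2-1}.
$$
The same bounds hold for the maximum nonlinearity of balanced functions. In particular,
$$
-\log(\mu_n-1)=n^{1-o(1)}\qquad\text{as $n\to\infty$ through odd values.}
$$
\end{corollary}
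\begin{proof}
The nonlinearity of $f$ is $2^{n-1}-\frac12\max|\W_f|$. So Theorem \ref{final} gives the lower bound. The number $2^n\mu_n^2$ is a perfect square and is at least $2^n$, which is not a square for odd $n$. Hence $\mu_n^2\geq1+2^{-n}$. This gives the strict upper bound and $-\log(\mu_n-1)\leq n+2$.
\end{proof}

\begin{remark}
The proof is an existence proof with large constants, and it gives nothing new for small $n$. We have not tried to reduce the exponent $12$. This method does need some logarithmic loss, because each special label stores an age and a generation number.
\end{remark}

\section{Conclusion}

We have constructed balanced Boolean functions in every large odd dimension whose Walsh coefficients exceed the bent bound $2^{n/2}$ by a factor of at most $1+2^{-cn/(\log n)^{12}}$. This replaces the error term in Schmidt's solution of the Patterson--Wiedemann and Dobbertin conjectures by an almost exponentially small one. It also determines $-\log(\mu_n-1)$ up to a power of $\log n$.

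We have not proved that $\mu_n\leq1+2^{-cn}$ for a fixed $c>0$, and the exact value of $\rho_n$ for large odd $n$ remains open. It would also be interesting to know whether idempotents can reach the bound of Theorem \ref{final}.

\end{document}
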